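\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj}{Maximal Symmetry Rank Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
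\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mreg}{M_{\mathrm{reg}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Non-negatively curved manifolds of maximal symmetry rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 57S15, 57S25}
\keywords{Torus action, non-negative curvature, symmetry rank, orbit space}

\begin{abstract}
We classify, up to equivariant diffeomorphism and in every dimension $n$, the closed, simply connected Riemannian $n$-manifolds of non-negative sectional curvature with an effective, isometric action of a torus of rank $\lfloor 2n/3\rfloor$. They are quotients of products of spheres by free linear torus actions, as predicted by the Maximal Symmetry Rank Conjecture. The main step is to show that the orbit space has boundary.
\end{abstract}

\maketitle

\section{Introduction}

An equivariant classification of torus actions usually has two stages. First one finds the local structure of the orbit space and the isotropy groups that occur along it. Then one shows, by means of a cross-section, that the orbit space weighted with these groups determines the action. Orlik and Raymond \cite{OR} did this for $T^2$-actions on $4$-manifolds. Corro, N\'u\~nez-Zimbr\'on and Zarei \cite{CNZ} did it for Alexandrov $4$-spaces, with the lower curvature bound serving only to restrict the local models. We study torus actions on manifolds of non-negative sectional curvature in arbitrary dimension.

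Grove and Searle \cite{GS} classified the positively curved manifolds with an isometric torus action of the largest possible rank. The analogue for non-negative curvature was conjectured by Galaz-Garc\'ia and Searle \cite{GGS} and sharpened by Escher and Searle \cite{ES}.

\begin{conj}
Let $T^k$ act effectively and isometrically on a closed, simply connected, non-negatively curved $n$-manifold $M$.
\begin{enumerate}
\item We have $k\leq\lfloor 2n/3\rfloor$.
\item If $k=\lfloor 2n/3\rfloor$, then $M$ is equivariantly diffeomorphic to the quotient of a product of spheres of dimensions at least three by a free linear action of a torus of rank at most $2n-3k$.
\end{enumerate}
\end{conj}

Our subject is the classification, Part (2). It was established for $n\leq 6$ in \cite{GGS,GGK} and for $n\leq 9$ in \cite{ES}; see \cite{Bar} for almost non-negative curvature in low dimensions. In higher dimensions it was known under a hypothesis on the isotropy. An action is \emph{isotropy-maximal} if some isotropy group has dimension $n-k$. Extending work of Wiemeler \cite{Wie1}, Escher and Searle classified the isotropy-maximal actions through their weighted orbit spaces. The case of an isotropy group of dimension $n-k-1$ is treated in \cite{ES,DES}, and rationally elliptic manifolds are treated in \cite{GKR,ES}.

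Thus the second stage of the classification is available. We carry out the first, and obtain the following result.

\begin{theorem}\label{T:A}
Let $T^k$ act effectively and isometrically on a closed, simply connected, non-negatively curved manifold $M$ of dimension $n\geq2$, with $k\geq\lfloor 2n/3\rfloor$. Then $k=\lfloor 2n/3\rfloor$ and the action is isotropy-maximal. Moreover, $M$ is equivariantly diffeomorphic to $\mathcal Z/T^j$ with a linear action, where $\mathcal Z$ is a product of spheres of dimensions at least three, $T^j$ acts freely and linearly, and $0\leq j\leq 2n-3k$. Hence the Maximal Symmetry Rank Conjecture holds.
\end{theorem}

The quotients that occur are listed in \cite[Section 1]{DES}, which gives the following.

\begin{corollary}
The manifold $M$ in Theorem~\ref{T:A} is rationally elliptic, and it is one of the following:
\begin{itemize}
\item for $n=3l$, the product $(S^3)^l$;
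\item for $n=3l-1$, either $S^5\times(S^3)^{l-2}$ or $(S^3)^l/T^1$;
\item for $n=3l-2$, one of $S^4\times(S^3)^{l-2}$, $S^7\times(S^3)^{l-3}$, $S^5\times S^5\times(S^3)^{l-4}$, $(S^5\times(S^3)^{l-2})/T^1$ and $(S^3)^l/T^2$.
\end{itemize}
\end{corollary}

Let $m=n-k$ be the dimension of the orbit space. Then $k\geq\lfloor2n/3\rfloor$ is equivalent to $k\geq 2m-2$. Theorem~\ref{T:A} follows by induction from the next statement, which says that the orbit space has boundary.

\begin{theorem}\label{T:C}
Let $T^k$ act effectively and isometrically on a closed, simply connected, non-negatively curved manifold, with $m\geq4$ and $k\geq 2m-2$. Then some circle in $T^k$ has a fixed point component of codimension two.
\end{theorem}

\begin{rem}\label{R:sharp}
Theorem~\ref{T:C} is sharp in two ways. Let $\chi\colon T^{2l}\to S^1$ be the product of the coordinates. The kernel of $\chi$ acts on $(S^3)^l$ with $k=2m-3$. The torus $T^{2l}$ acts on $(S^3)^l\times S^1$, through $\chi$ on the last factor, with $k=2m-2$. In neither case does a circle fix a submanifold of codimension two. The second example is one of the local models below, and it can only be excluded by a global argument.
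\end{rem}

The proof uses several earlier ideas. Wilking applied the Gauss equation of a torus orbit to symmetry rank in quasi-positive curvature; see \cite{Mou}. Our first dimension count adapts Florit's estimate for submanifolds of non-positive extrinsic curvature \cite{Flo}, which rests on lemmas of Otsuki and Moore (see \cite{DT}). The splittings we find are analogous to those of Florit and Zheng \cite{FZ}. Such pointwise arguments say nothing about Killing fields that are parallel on an open set. We replace these fields by concave distance functions with pairwise obtuse gradients, which behave like the distances to boundary strata studied by W\"orner \cite{Wor}.

\vspace*{1em}
Section~\ref{S:prelim} collects the results we quote and the formulas for commuting Killing fields. In Section~\ref{S:plateau} we study the sets on which a vector field is parallel. In Section~\ref{S:local} we show that the orbit space has three possible local structures, and in Section~\ref{S:twisted} we exclude the one coming from Remark~\ref{R:sharp}. Theorem~\ref{T:C} is proved in Section~\ref{S:boundary}, and Theorem~\ref{T:A} in Section~\ref{S:class}.

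\section{Preliminaries}\label{S:prelim}

Throughout, $M$ is closed, simply connected and non-negatively curved. In particular, it has no non-zero parallel vector field. A torus $T$ of rank $k$ acts effectively and isometrically, and we identify the elements of its Lie algebra $\ft$ with Killing fields.

\subsection{Group actions}
Let $\Mreg$ be the set of points with finite isotropy. The other points are \emph{singular}. At a point of $\Mreg$ we identify the tangent space to the orbit, or vertical space, with $\ft$, and we denote its orthogonal complement by $\cH$. The curvature tensor $R^*$ of the orbifold $\Mreg/T$ is regarded as a tensor on $\cH$.

Let $p$ be singular, with isotropy algebra $\ft_p$ of dimension $r$. The slice representation of $\ft_p$ is $\CC^q\oplus\RR^a$, with $q\geq r$ non-zero weights. We call $p$ \emph{standard} if $q=r$. In that case the weights form a basis, so each of the $q$ coordinates is rotated by a circle that fixes the others. Such a circle has a fixed point component of codimension two.

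\begin{lem}\label{L:standard}
If the quotient of the slice representation at $p$ has zero curvature at some point with finite isotropy, then $p$ is standard. This applies if $R^*$ is bounded along a geodesic that leaves $p$ orthogonally to its orbit and enters $\Mreg$.
\end{lem}

\begin{proof}
Let $v$ be such a point of the slice. By O'Neill's formula, $\ip{Zx}{x'}=0$ for all $Z\in\ft_p$ and all $x,x'\in\CC^q$ orthogonal to $\ft_pv$. A generic $Z$ is invertible on $\CC^q$, so $2q-r\leq r$. The second statement follows by rescaling at $p$.
\end{proof}

We quote two theorems. For the smoothness assertion in the first, see also \cite{Wie2} and the remark on it in \cite[Section 2]{DES}.

\begin{thm}[\cite{ES}]\label{T:ES}
If the action on $M$ is isotropy-maximal, then $M$ is equivariantly diffeomorphic to the quotient, by a free linear torus action, of a product $\mathcal Z$ of spheres of dimensions at least three, with $\dim\mathcal Z\leq3n-3k$. If $n\leq9$ and $k=\lfloor2n/3\rfloor$, then the action is isotropy-maximal.
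\end{thm}

\begin{thm}[\cite{Spi}, {\cite[Section 2]{DES}}]\label{T:cyclic}
If a circle acting isometrically on $M$ has a fixed point component of codimension two, then that component has cyclic fundamental group.
\end{thm}

\subsection{Commuting Killing fields}
Write $\curv(X,Y)=\ip{R(X,Y)Y}{X}$, and define $\curv^*$ in the same way from $R^*$. Since the curvature is non-negative, $\curv(X,Y)=0$ implies $R(X,Y)Y=0$. If $\curv(X,\cdot)=0$, then $\ip{R(X,\cdot)\cdot}{\cdot}$ is totally skew, so it vanishes by the Bianchi identity. We then say that $X$ lies in the \emph{nullity} of $R$.

For $K,L\in\ft$ put
\[
A_K=\nabla K,\qquad B(K,L)=A_KL=-\tfrac12\nabla\ip KL,\qquad H_{KL}=\tfrac12\Hess\ip KL .
\]
The endomorphism $A_K$ is skew, and $B$ is the second fundamental form of the orbits. We have the standard identities
\begin{gather}
\nabla_XA_K=R(X,K),\qquad R(K,L)=[A_K,A_L],\qquad R(X,L)K=-H_{KL}X-A_LA_KX,\label{E:R}\\
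\curv(X,K)=|A_KX|^2-H_{KK}(X,X),\qquad \curv(K,L)=|B(K,L)|^2-\ip{B(K,K)}{B(L,L)}.\label{E:Gauss}
\end{gather}
For a plane of zero curvature we have $R(K,L)L=0$, and therefore
\begin{equation}\label{E:zero}
B(K,L)=0\ \text{ and }\ B(K,K)\perp B(L,L)\quad\Longrightarrow\quad A_KB(L,L)=0 .
\end{equation}

Put $B_K=B(K,\cdot)$, and $S_x=\ip{B(\cdot,\cdot)}{x}$ for $x\in\cH$. The vertical part of $A_Kx$ is dual to $-S_x(K,\cdot)$, and we denote its horizontal part by $F_Kx$. By O'Neill's formula, $\curv^*(x,x')=0$ implies $\ip{F_Kx}{x'}=0$ for all $K$.

If $\xi\in\ft^*$ vanishes on $\ft_p$, let $Y_\xi$ be the vector tangent to the orbit at $p$ with $\ip{Y_\xi}{Z}=\xi(Z)$ for all $Z\in\ft$. Put $\Psi_\xi=|Y_\xi|^2$. On $\Mreg$ we have $\nabla\Psi_\xi=2B(Y_\xi,Y_\xi)$.

\begin{lem}\label{L:Riccati}
Let $\gamma$ be a horizontal geodesic meeting $\Mreg$, with $F_Z\gamma'=0$ for all $Z\in\ft$. Then the vertical spaces extend to a parallel bundle along $\gamma$, and the following hold.
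\begin{enumerate}
\item If $\gamma(\RR)\subset\Mreg$, then every $Z\in\ft$ is parallel along $\gamma$.
\item If $\xi$ vanishes on the isotropy algebras along $\gamma$, then $\Psi_\xi\circ\gamma$ is smooth and convex. If it is constant, then $Y_\xi$ is the restriction of an element of $\ft$ that is parallel along $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
At a singular time, divide the vanishing Killing fields by the parameter. This gives a smooth frame of the vertical spaces and shows that $Y_\xi$ is smooth. The hypothesis says that the resulting bundle is parallel. At regular times the symmetric operator $SZ=Z'$ satisfies $S'+S^2+R(\cdot,\gamma')\gamma'=0$. A solution defined on all of $\RR$ vanishes, which is (1). Since $Y_\xi'=-SY_\xi$, we get $\Psi_\xi''=6|SY_\xi|^2+2\curv(Y_\xi,\gamma')$, which gives (2).
\end{proof}

\section{Locally parallel vector fields}\label{S:plateau}

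\subsection{Plateaus}

\begin{lem}\label{L:radial}
There is $\varepsilon>0$ with the following property. If $\gamma\colon[0,t]\to M$ is a unit speed geodesic, $0<t\leq\varepsilon$, and $A_K\gamma'(0)=0$, then $\ip{B(K,K)}{\gamma'(t)}\geq0$. Equality holds only if $K$ is parallel along $\gamma$.
\end{lem}

\begin{proof}
Put $I=\int_0^t\curv(K,\gamma')$. The Jacobi equation gives $|K''|^2\leq C\curv(K,\gamma')$, so $|K'|^2\leq CtI$ on $[0,t]$. For small $t$ it follows that
\[
-\ip{B(K,K)}{\gamma'(t)}=\ip{K'}{K}(t)=\int_0^t|K'|^2-I\leq-\tfrac12I.\qedhere
\]
\end{proof}

Suppose that $K\neq0$, and that in a small convex ball the set $Q=\{A_K=0\}$ has interior points. By Lemma~\ref{L:radial}, $|K|$ is non-increasing along the geodesics of the ball that start in $Q$. So $|K|$ attains its maximum over the ball at every point of $Q$. Conversely, if $|K|$ is maximal at $p$, then $K$ is parallel along every geodesic from $Q$ to $p$. Their directions span $T_pM$, so $p\in Q$. The same conclusion holds if $B(K,K)$ vanishes at $p$. Thus $Q$ is the maximum set of $|K|$ in the ball, and it is convex.

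Hence a component $\cP_K$ of $\{A_K=0\}$ with interior points is compact, invariant and locally convex. We call it a \emph{plateau} of $K$.

We need the same notion for parallel fields that do not come from $\ft$. For $\tau\in T$, call a non-zero $v\in T_pM$ \emph{$\tau$-flat} if the geodesic $c(s)=\exp(sv)$, $0\leq s\leq1$, ends at $\tau p$, parallel transport along $c$ equals $d\tau$, and $R(\cdot,c')c'=0$. Then $c$ has no conjugate points. So for $p'$ near $p$ there is a unique $v(p')$ near $v$ with $\exp v(p')=\tau p'$, and it depends smoothly on $p'$.

\begin{lem}\label{L:loops}
Let $\cP\subset TM$ be a component of the set of $\tau$-flat vectors that contains a continuous vector field over an open set. Then $\cP$ is compact. Near each $v\in\cP$ it consists of the vectors $v(p')$ with $|v(p')|=|v|$, and it projects onto a convex set with interior points. On this set $v(\cdot)$ is parallel.
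\end{lem}

\begin{proof}
Work in a small ball on which $v(\cdot)$ is defined, and put $f=\frac12|v(\cdot)|^2$. Let $\gamma$ be a unit speed geodesic with $v(\gamma(0))$ $\tau$-flat, and let $c_t(s)=\exp(sv(\gamma(t)))$. Let $J=\partial_tc$, and let $E$ be the parallel field along $c_t$ with $E(0)=\gamma'(t)$. Put
\[
a(t)=E(1)-d\tau\,\gamma'(t),\qquad\kappa(t)=\int_0^1\curv(E,c_t')\,ds .
\]
The Jacobi field $J$ has boundary values $\gamma'$ and $d\tau\,\gamma'$. Both $|R(E,c')c'|^2$ and $|R(c',E)E|^2$ are at most $C\curv(E,c')$. The first bound gives $|J-E|\leq C(|a|+\sqrt\kappa)$. As $\nabla_s\nabla_tE=R(c',J)E$, the second then gives $|a'|\leq C(|a|+\sqrt\kappa)$. Since $a(0)=0$, we obtain $|a(t)|^2\leq Ct\int_0^t\kappa$.

Now $(f\circ\gamma)''$ is the index form of $J$. Comparing $J$ with $E-s\bar a$, where $\bar a$ is the parallel extension of $a$, gives $(f\circ\gamma)''\leq C|a|^2-\kappa/2$. Also $(f\circ\gamma)'(0)=0$. Hence $(f\circ\gamma)'(t)\leq-\frac14\int_0^t\kappa$ for small $t$.

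So $f$ is non-increasing along $\gamma$. If it is constant, then $\kappa=0$, $a=0$ and $J=E$. Exactly as for $|K|$ above, if the set where $v(\cdot)$ is $\tau$-flat has interior points in the ball, then it is the maximum set of $f$ and it is convex. Having interior points nearby is therefore an open and closed condition on $\cP$. Finally, $|v|$ is constant on $\cP$, and $\nabla_{\gamma'}v=J'(0)=0$.
\end{proof}

We also call $\cP$ a plateau, and give it the metric pulled back from $M$. A plateau without boundary would give a parallel field on $M$, so every plateau has boundary. The distance $d$ to the boundary of a compact, locally convex set is concave \cite[Theorem 1.10]{CG}. If the set is invariant, then at interior points
\begin{equation}\label{E:monotone}
\text{the derivative of $d$ in the direction $B(Z,Z)$ is non-negative for all $Z\in\ft$.}
\end{equation}
Indeed, the midpoint of the two points $\exp(\pm sZ)p$ is $\exp_p(\frac12s^2B(Z,Z)+o(s^2))$.

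\subsection{Distance functions with obtuse gradients}
Put $N_p=\{K\in\ft: A_K(p)=0\}$.

\begin{prop}\label{P:walls}
Every non-empty invariant open subset of $M$ contains a connected invariant open set $O$ of principal points such that:
\begin{enumerate}
\item $N_p=N$ is independent of $p\in O$;
\item $N$ has a basis $K_1,\dots,K_\nu$ for which the distances $d_a$ to the boundaries of the plateaus $\cP_{K_a}\supset O$ satisfy $\ip{\nabla d_a}{\nabla d_b}\leq0$ for $a\neq b$, wherever both gradients exist in $O$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $O$ on which $\dim N_p$ is constant, and let $K(p)\in N_p$ be a smooth section. Differentiating in a direction $X$ gives $R(X,K)+A_{\dot K}=0$. Then $\curv(X,K)=-\ip{A_K\dot K}{X}=0$. So $K$ lies in the nullity of $R$, and $A_{\dot K}=0$. This proves (1).

For $0\neq K\in N$, the distance $d_K(x)$ is the largest radius of a ball about $x$ on which $K$ is parallel. Let $\gamma$ be a shortest geodesic from $x$ to $\partial\cP_K$, and let $p_t=\gamma(d_K(x)+t)$. By convexity $p_t\notin\cP_K$ for small $t>0$, so $B(K,K)\neq0$ at $p_t$. As $t\to0$, the directions at $p_t$ of short geodesics coming from the ball exhaust the open hemisphere about $\gamma'$. By Lemma~\ref{L:radial},
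\begin{equation}\label{E:angle}
\angle\big(B(K,K),\gamma'\big)\to0\quad\text{at $p_t$, as $t\to0$},
\end{equation}
with a rate that depends only on the ball and on $\gamma$.

Since $d_{K+L}\geq\min(d_K,d_L)$, the values of $d_K(x)$ define a filtration of $N$. Shrink $O$ about a point where the number of these values is maximal. As all $d_K$ are $1$-Lipschitz, the filtration is then constant on $O$.

Suppose that one of its steps has dimension at least two. Then there is a plane $\Pi\subset N$ whose non-zero elements all have the same function $d_K$ on $O$. At a point of differentiability they also have the same $\gamma$. By \eqref{E:angle}, $S_{\gamma'}$ is positive definite on $\Pi$ at $p_t$, and the other components of $B$ are negligible in comparison. For an $S_{\gamma'}$-orthonormal pair $K,L\in\Pi$, equation \eqref{E:Gauss} gives $\curv(K,L)=-1+o(1)$, a contradiction.

Hence there is a basis with $d_1<\dots<d_\nu$ on $O$. Let $a<b$, and take $\gamma$ and $p_t$ for $K_a$. For small $t$, the segment from $x$ to $p_t$ lies in the interior of $\cP_{K_b}$. By \eqref{E:monotone} and \eqref{E:angle}, the right derivative of $d_b\circ\gamma$ at $p_t$ is at least $-o(1)$. By concavity, its derivative at $x$ is non-negative. Since $\gamma'(0)=-\nabla d_a$, this proves (2).
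\end{proof}

\section{Local structure of the orbit space}\label{S:local}

\subsection{Good points}
Take $O$ and $d_1,\dots,d_\nu$ as in Proposition~\ref{P:walls}. On $O\times T^\nu$ consider the metric
\[
g+\sum_a d_a^2\,d\theta_a^2 .
\]
It is invariant under $T\times T^\nu$, whose Lie algebra we denote by $\fa=\ft\oplus\spn(\partial_1,\dots,\partial_\nu)$. The orbit space, $\cH$ and $R^*$ are unchanged. In this section the notation of Section~\ref{S:prelim} refers to the new metric and to $\fa$. Each $S_x$ is block diagonal for $\fa=\ft\oplus\RR\partial_1\oplus\dots\oplus\RR\partial_\nu$, and
\[
B(\partial_a,\partial_a)=-d_a\nabla d_a,\qquad F_{\partial_a}=0,\qquad\{Z\in\fa:A_Z=0\}=N,\qquad\dim\fa/N=k .
\]

By Alexandrov's theorem \cite[Theorem 14.1]{Vil}, at almost every point all $\nabla d_a$ are differentiable. There the metric has a $2$-jet. Its curvature operator is block diagonal, with blocks $R$, $-\Hess d_a/d_a$ and $-\ip{\nabla d_a}{\nabla d_b}/d_ad_b$. So its sectional curvature is non-negative, and \eqref{E:R}--\eqref{E:zero} hold.

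We shall differentiate vectors that are defined by algebraic conditions. Let $\jmath(p)$ be the list of all $Z(p)$ and $A_Z(p)$, for $Z$ in a basis of $\fa$, written in an invariant orthonormal frame. We use finitely many semialgebraic conditions on $\jmath$ together with a tuple of vectors. By cylindrical decomposition \cite{BCR}, the space of values of $\jmath$ has a finite partition into submanifolds such that every solution of one of these conditions extends to a smooth local family of solutions over its stratum.

Call $p$ \emph{good} if all $\nabla d_a$ are differentiable at $p$ and $p$ is a density point of the preimage of the stratum of $\jmath(p)$. Almost every point of $O$ is good. At a good point, a solution extends to an invariant field of solutions that is defined on a set of good points of density one at $p$ and is differentiable at $p$. We call this field a \emph{variation}. Any identity that holds along a variation can be differentiated at $p$.

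\begin{definition}
Let $m=4$. A point of $\Mreg$ is a \emph{product point} if $\cH$ is an orthogonal sum of two planes, with area forms $\omega_1,\omega_2$, such that $R^*$ and every $\nabla_wR^*$ lie in the span of $\omega_1\otimes\omega_1$ and $\omega_2\otimes\omega_2$. This is a closed condition.
\end{definition}

For a subspace $\fb\subset\fa$, let $\cone(\fb)$ be the closed convex cone generated by the vectors $B(Z,Z)$ with $Z\in\fb$.

\begin{prop}\label{P:local}
We have $k\leq2m$. If $k=2m$ and $m\geq2$, then $R^*=0$ on $O$. If $k\geq2m-2$ and $m\geq4$, then every good point is of one of the following types.
\begin{itemize}
\item[(A)] There is a unit vector $e\in\cH$ with $S_e\neq0$. It has a variation that lies in the nullity of $R^*$ and has zero covariant derivative in the orbit space at the given point.
\item[(B)] We have $m=4$, and the point is a product point.
\item[(C)] We have $k=2m-2$, and the $\nabla d_a$ are orthonormal. There is a unit vector $y\in\cH$ such that $\cone(\fa)=\spn B(\ft,\ft)=y^\perp\cap\cH$ and the $F_Z$ span $y\wedge\cH$. The common kernel in $TM$ of the $A_Z$, $Z\in\ft$, is $N\oplus\RR V$, where $V$ has horizontal part $y$.
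\end{itemize}
\end{prop}

\begin{rem}\label{R:general}
The proof is local. It uses only that $N_p$ is constant, that $\dim\fa/N=k$, and that the $d_a$ are invariant concave distance functions with obtuse gradients. In Section~\ref{S:twisted} we apply it to a larger torus, for which $\nu\neq\dim N$.
\end{rem}

For the rest of the section we fix a good point.

\subsection{Asymptotic vectors}
Call $K\in\fa$ \emph{asymptotic} if $B(K,K)=0$. If $B(K+iL,K+iL)=0$, then $B(K,L)=0$ and $B(K,K)=B(L,L)$, so $K$ and $L$ are asymptotic by \eqref{E:Gauss}. This gives Otsuki's lemma: a subspace $\fb$ with $\dim\fb>\dim\spn B(\fb,\fb)$ contains a non-zero asymptotic vector.

\begin{lem}\label{L:star}
Let $K$ be asymptotic. Then $\im H_{KK}\subset\im B_K$. Moreover, there is a linear endomorphism $\Lambda$ of the tangent space with the following properties.
\begin{enumerate}
\item $\Lambda w-2A_Kw$ is vertical, and it vanishes when $w$ is vertical.
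\item $\ip{\Lambda w}{A_Kw}>0$ whenever $A_Kw\neq0$. In particular, $\im\Lambda$ and $\ker A_K$ span the tangent space.
\item $A_ZX\perp\im\Lambda$ for all $Z\in\ker B_K$ and $X\in\ker A_K$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a variation of $K$ and of a basis of $\ker B_K$ that preserves the equations $B(K,K)=B(K,Z)=0$. Differentiating in the direction $w$ gives
\[
H_{KK}w=2A_K\dot K_w,\qquad H_{KZ}w=A_Z\dot K_w+A_K\dot Z_w .
\]
The first equation proves the first claim. Put $\Lambda w=\dot K_w+2A_Kw$. Then (1) holds, and by \eqref{E:Gauss}
\[
\ip{\Lambda w}{A_Kw}=2|A_Kw|^2-\tfrac12H_{KK}(w,w)\geq\tfrac32|A_Kw|^2 .
\]
So $A_K\Lambda$ is injective on $\im A_K$, which proves (2).

For $X\in\ker A_K$ we have $H_{KK}X=0$. Hence $\curv(X,K)=0$ and $R(X,K)X=0$. Polarizing gives $R(X,K)Z+R(Z,K)X=0$, which by \eqref{E:R} reads $H_{KZ}X=-2A_KA_ZX$. Pairing with $w$ and using the second equation gives $2\ip{A_ZX}{A_Kw}=-\ip{A_ZX}{\dot K_w}$. This is (3).
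\end{proof}

Let $\mathcal T$ be the orthogonal complement of $\spn B(\fa,\fa)$ in the tangent space. It contains $\fa$, and every $A_Z$ maps $\mathcal T$ into $\cH$.

\begin{lem}\label{L:Q}
Suppose that $B$ vanishes on $\spn(K,L)$.
\begin{enumerate}
\item For $X,Y\in\mathcal T$ we have $|A_KY+A_LX|^2\geq4\ip{A_KX}{A_LY}$.
\item If $B_L=CB_K$ on a subspace $\fb\subset\fa$, for an endomorphism $C$ of $B_K(\fb)$, then $C$ is symmetric.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\curv(K,L)=0$, the coefficient of $\varepsilon^2$ in $\curv(K+\varepsilon X,L+\varepsilon Y)$ is non-negative. It equals
\[
\curv(X,L)+\curv(K,Y)+2\ip{R(X,L)Y}{K}+2\ip{R(X,Y)L}{K}.
\]
By Lemma~\ref{L:star} and polarization, $H_{KK}$, $H_{KL}$ and $H_{LL}$ vanish on $\mathcal T$. So \eqref{E:R} gives $\ip{R(X,L)Y}{K}=-\ip{A_KX}{A_LY}$, and the Bianchi identity gives $\ip{R(X,Y)L}{K}=\ip{A_KY}{A_LX}-\ip{A_KX}{A_LY}$. This proves (1).

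In (2) we get $|y+Cx|^2\geq4\ip{x}{Cy}$ for all $x,y\in B_K(\fb)$. Taking $y=2C^{t}x-Cx$ gives $\ip{C^{t}x}{Cx}\geq|C^{t}x|^2$. Summing over an orthonormal basis gives $\operatorname{tr}C^2\geq|C|^2$, so $C=C^{t}$.
\end{proof}

\subsection{Split subspaces}
Suppose that $A_Zx=0$ along a variation of $Z$ and of a tangent vector $x$. Differentiating and pairing with $Z$ gives
\begin{equation}\label{E:P}
\ip{R(w,Z)Z}{x}=-\ip{\nabla_wx}{B(Z,Z)} .
\end{equation}
For a subspace $D\subset\cH$, let $D^\perp$ be its orthogonal complement in $\cH$, and let $\fa_D$ be the common kernel of the forms $S_x$ with $x\in D$.

\begin{definition}
The subspace $D$ is \emph{split} if the following hold.
\begin{enumerate}
\item $A_ZD=0$ for all $Z\in\fa_D$, and $B(\fa_D,\fa_D)$ spans $D^\perp$.
\item $D^\perp=D_1+D_0$ for subspaces with $D_1\subset\cone(\fa_D)$. If $D_0\neq0$, there is a subspace $\fb\subset\fa$ with $\cone(\fb)=D$ and $A_ZD_0=0$ for all $Z\in\fb$.
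\end{enumerate}
\end{definition}

This is a semialgebraic condition on $\jmath$ and $D$. To verify it we shall use that $B_L(\fb)\subset\cone(\fb)$ whenever $L\in\fb$ is asymptotic.

\begin{lem}\label{L:split}
If $D$ is split, then its variation has zero covariant derivative in the orbit space, and $\curv^*(x,w)=0$ for all $x\in D$ and $w\in D^\perp$.
\end{lem}

\begin{proof}
Take a variation of all the subspaces involved. Let $x_0\in D_0$. By \eqref{E:P}, $\ip{\nabla_{x_0}x_0}{\cdot}\leq0$ on $\cone(\fb)=D$, so it vanishes there. Hence $\curv(x_0,Z)=0$ for $Z\in\fb$, and \eqref{E:P} gives $\nabla_wx_0\perp D$ for all $w$.

Let $x\in D$. We have just seen that $\nabla_xx\perp D_0$. By \eqref{E:P}, $\ip{\nabla_xx}{\cdot}\leq0$ on $\cone(\fa_D)$, so also $\nabla_xx\perp D_1$. Thus $\curv(x,Z)=0$ for all $Z\in\fa_D$, and \eqref{E:P} gives $\nabla_wx\perp D^\perp$ for all $w$. This is the first claim. By \eqref{E:R} and polarization we also obtain
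\begin{equation}\label{E:H}
H_{ZZ'}x=0,\qquad H_{ZZ''}(x,x')=0\qquad(Z,Z'\in\fa_D,\ Z''\in\fa,\ x,x'\in D).
\end{equation}

The space $\fa_D$ is spanned by $\fa_D\cap\ft$ and some of the $\partial_a$. The Jacobi operator of $x$ for $R^*$ is positive semidefinite. So it suffices to show that $\curv^*(x,B(Z,Z))=0$ for $Z\in\fa_D\cap\ft$ and for $Z=\partial_a\in\fa_D$.

In the first case $\varphi=\frac12|Z|^2$ is a smooth function on the orbit space. Differentiating $S_{x'}(Z,\cdot)=0$ in the direction $x$ and using \eqref{E:H} gives $\dot Z_x\in\fa_D$. The identity $H_{ZZ}x=0$ holds along the variation, and its derivative is
\[
(\nabla_w\Hess\varphi)(x,w')=-2H_{Z\dot Z_w}(x,w').
\]
By \eqref{E:H} this vanishes if $w=x$ or $w'=x$. The Ricci identity then gives $\ip{R^*(w,x)\nabla\varphi}{x}=0$ for all $w$, as required.

In the second case $x\perp\nabla d_a$ and $\Hess d_a(x,x)=0$. In the orbit space, let $\gamma\colon[0,t]\to O/T$ be a short geodesic in the direction $-\nabla d_a$, and let $E$ be the parallel extension of $x$. The derivative of $d_a$ in the direction $E(t)$ is zero, so $d_a(\exp sE(t))\leq d_a(\gamma(0))-t$ by concavity. Since $d_a$ is $1$-Lipschitz, the second variation formula gives
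\[
d_a(\exp sx)\leq d_a(\gamma(0))-\frac{s^2}2\int_0^t\curv^*(E,\gamma')+O(s^3).
\]
Hence $\curv^*(x,\nabla d_a)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:local}}
Put $\delta=2m-k$.

\medskip\noindent\emph{Step 1: a dimension count.}
Choose an asymptotic $K$ for which $B_K$ has maximal rank $\rho$ and, subject to this, $A_K$ has maximal rank. Put
\[
U=\ker B_K,\qquad\cH'=\im B_K,\qquad\cH_0=\spn B(U,U),\qquad W=\{L\in U:B(L,L)=0\}.
\]
By \eqref{E:zero}, $A_K\cH_0=0$, so $\cH_0\perp\cH'$. For $L\in W$ all $K+tL$ are asymptotic. Maximality of $\rho$ gives $B_L(U)\subset\cH'$, and hence $B_L(U)=0$. So $W$ is a linear subspace containing $N$, and $A_L\cH_0=0$ by \eqref{E:zero}. Maximality of the rank of $A_K$ gives $A_L(\ker A_K)\perp\ker A_K$. Together with Lemma~\ref{L:star}, this shows that
\begin{equation}\label{E:kernel}
\ker A_K\subset\ker A_L\qquad(L\in W).
\end{equation}

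Let $s=\dim W/N$, $j=\dim U/W$, $h=\dim\cH_0$ and $c=m-\rho-h$. Then $k=\rho+j+s$, so
\begin{equation}\label{E:delta}
\delta=(\rho-s)+(2h-j)+2c .
\end{equation}
Otsuki's lemma gives $j\leq h$.

Choose $Y\in\mathcal T$ such that the map $L\mapsto A_LY$ has maximal rank on $W$. Suppose that $L_0\in W$ and $A_{L_0}Y=0$. By maximality, $A_{L_0}\mathcal T$ lies in the image of this map. By Lemma~\ref{L:Q}(1), applied to multiples of $Y$, it is orthogonal to that image. So $A_{L_0}\mathcal T=0$. In particular $B_{L_0}=0$, and \eqref{E:zero} shows that $A_{L_0}$ also vanishes on $\spn B(\fa,\fa)$. Thus $L_0\in N$. Therefore $W/N$ embeds in $\cH_0^\perp$, and $s\leq\rho+c$. Now \eqref{E:delta} gives $\delta\geq h+c\geq0$, which is the first assertion.

\medskip\noindent\emph{Step 2: roots.}
From now on $\delta\leq2$. Suppose that $c=2$. Then $h=0$ and $s=m$, so $L\mapsto A_LY$ maps $W$ onto $\cH$ for generic $Y\in\mathcal T$. The horizontal part of $Y$ is orthogonal to every $A_LY$, so $Y$ is vertical. We can then choose $L\in W$ such that $Y+L$ is asymptotic, and $B_{Y+L}$ is onto. This contradicts $\rho<m$. So $c\leq1$.

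If $c=1$, let $y\in\cH$ be a unit vector orthogonal to $\cH'\oplus\cH_0$. Then $A_Ky\in\cH'$, so $y+Z\in\ker A_K$ for some $Z\in\fa$. By \eqref{E:kernel}, $A_L\mathcal T\perp y$ for all $L\in W$.

Thus, whether $c=0$ or $c=1$, we have $A_L\mathcal T\subset\cH'$ and $s\leq\rho$. We can write $B_L=C_LB_K$ for an endomorphism $C_L$ of $\cH'$. By Lemma~\ref{L:Q}(2), $C_L$ and $C_L(1+tC_{L'})^{-1}$ are symmetric for all $L,L'\in W$ and small $t$. So the $C_L$ commute, and there is an orthogonal decomposition
\[
\cH'=\cH_1\oplus\dots\oplus\cH_r,\qquad C_L=\beta_i(L)\ \text{on }\cH_i,
\]
with distinct $\beta_i\in W^*$ and $\beta_i(K)=1$. If $C_L=0$, then $A_L=0$ by \eqref{E:zero} and \eqref{E:kernel}. Hence $r\geq s$.

If $c=0$, then \eqref{E:delta} gives $\sum_i(\dim\cH_i-1)+2h-j\leq\delta$. Since $j\geq1$ when $h\geq1$, this forces $j=h$. If $\delta=0$, then $c=h=0$ and all $\cH_i$ are lines. If $m\geq4$, there are three possibilities:
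\begin{itemize}
\item $c=0$ and some $\cH_i$ is a line;
\item $c=h=0$, $m=4$, $r=s=2$, and $\cH_1,\cH_2$ are planes;
\item $c=1$, $\delta=2$, $h=0$ and $r=s=\rho=m-1$.
\end{itemize}
We treat them in turn.

\medskip\noindent\emph{Step 3: if $c=0$ and $\cH_1=\RR e$, then $\RR e$ is split.}
By Lemma~\ref{L:split}, this gives type (A), and it gives $R^*=0$ when $\delta=0$.

Put $D_1=\cH'\cap e^\perp$. Choose $L\in W$ on which $\beta_1$ vanishes and the other $\beta_i$ do not. Then $\im B_L=D_1$ and $\ker B_L=U\oplus\RR Z_0$, where $B_KZ_0=e$. By \eqref{E:zero}, the restriction of $B$ to $\ker B_L$ takes values in $\RR e\oplus\cH_0$.

Let $U'$ be a complement of $W$ in $U$. Since $j=h$, the $\cH_0$-component of $B(\zeta,\zeta)$ vanishes for some non-zero $\zeta\in(U'\oplus\RR Z_0)\otimes\CC$. The $Z_0$-coefficient of $\zeta$ is non-zero, because $U'$ contains no non-zero asymptotic vector. Adding a complex multiple of $K$, we achieve $B(\zeta,\zeta)=0$. A multiple of the real or the imaginary part of $\zeta$ is then an asymptotic vector $K'\in\ker B_L$ with $B(K,K')=e$.

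All $L+tK'$ are asymptotic, and $B_L$ has rank $\rho-1$. By maximality of $\rho$, the map $B_{K'}$ has rank at most one on $\ker B_L$. So $B_{K'}(U)\subset\RR e$.

Let $\fc=\{Z:S_e(Z,K)=S_e(Z,K')=0\}$. Then $L\in\fc$, and
\[
\fa=\fc\oplus\spn(K,K'),\qquad U=(U\cap\fc)\oplus\RR K .
\]
For $u\in U\cap\fc$ we have $B(K,u)=B(K',u)=0$. Applying \eqref{E:zero} to $(K',u)$ and to $(u,K+K')$ gives
\[
A_{K'}\cH_0=0,\qquad A_ue=0 .
\]
Therefore $B_K$, $B_{K'}$ and $B_L$ induce maps $\fc/(U\cap\fc)\to D_1$. The last is an isomorphism, and it transfers $S_e$ to a quadratic form on $D_1$. By Lemma~\ref{L:Q}(2), $B_K=CB_L$ and $B_{K'}=C'B_L$ on $\fc$, with $C$ and $C'$ symmetric.

Let $Z\in\fc$ be such that $B_LZ$ is an eigenvector of $C\pm C'$ with eigenvalue $\lambda$. Put $Z'=K\pm K'-\lambda L$. Then $B(Z,Z')=0$ and $B(Z',Z')=\pm2e$, so \eqref{E:Gauss} gives $\mp S_e(Z,Z)\geq0$. Sum over an orthonormal eigenbasis for each sign. The trace of $S_e$ on $D_1$ is then both non-positive and non-negative, so all these inequalities are equalities. By \eqref{E:zero}, $A_Ze=0$.

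Hence $A_Ze=0$ for all $Z\in\fc$, and $\fc=\fa_{\RR e}$. The line $\RR e$ is split, with $D_1=B_L(\fc)$, $D_0=\cH_0$ and $\fb=\spn(K,K')$.

\medskip\noindent\emph{Step 4: two planes.}
Choose $L_1,L_2\in W$ with $\im B_{L_i}=\cH_i$. By \eqref{E:zero}, $B$ takes values in $\cH_1$ on $\ker B_{L_2}$, these values span $\cH_1$, and $A_{L_2}\cH_1=0$. Since $A_{L_2}$ has rank at least four, its kernel is $\ker B_{L_2}\oplus\cH_1$. The same holds with the indices exchanged.

Apply Lemma~\ref{L:star} to $L_2$. By (1) and (2), $\im\Lambda=\cH_2\oplus\fc$ for a subspace $\fc\subset\fa$ with $\fc+\ker B_{L_2}=\fa$. By (3), $S_x(\ker B_{L_2},\fc)=0$ for $x\in\cH_1$. Taking $L_1\in\ker B_{L_2}$ shows that $\fc\subset\ker B_{L_1}$, so $S_x(\fc,\fc)=0$ as well. Thus $\fa_{\cH_1}$ contains $\fc$ and $L_2$, and $\cone(\fa_{\cH_1})=\cH_2$. Likewise $\cone(\fa_{\cH_2})=\cH_1$. Applying \eqref{E:zero} to $Z\in\fa_{\cH_1}$ and $Z'\in\fa_{\cH_2}$ gives $A_Z\cH_1=0$. So $\cH_1$ is split.

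Let $\mathcal S$ be the space of curvature tensors with $R(x,w)w=R(w,x)x=0$ for all $x\in\cH_1$ and $w\in\cH_2$. Such a tensor is determined by the curvatures of $\cH_1$ and $\cH_2$ and by the number $t$ with
\[
\ip{R(x,w)w'}{x'}=t\,\omega_1(x,x')\,\omega_2(w,w').
\]
In particular it is invariant under $\mathrm{SO}(2)\times\mathrm{SO}(2)$. By Lemma~\ref{L:split}, $R^*\in\mathcal S$ at every good point with a split plane, and the splitting has zero derivative. Differentiating twice shows that $\nabla R^*$ and $\nabla^2R^*$ take values in $\mathcal S$.

By the Ricci identity, the tensor $R^*(x,w)\cdot R^*$ lies in $\mathcal S$. Since $R^*(x,w)\in\cH_1\wedge\cH_2$, its average over $\mathrm{SO}(2)\times\mathrm{SO}(2)$ is zero. So it vanishes. If $t\neq0$, the $R^*(x,w)$ generate $\mathfrak{so}(4)$. Then $R^*$ has constant curvature, necessarily zero, which is absurd. Thus $t=0$ at all such points. Differentiating once more, we obtain type (B).

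\medskip\noindent\emph{Step 5: the case $c=1$.}
Put $l=m-1\geq3$. We have $U=W$ and an orthonormal basis $e_1,\dots,e_l,y$ of $\cH$, with $\cH_i=\RR e_i$. There are $K_i\in W$ with $B_{K_i}=\ell_i\otimes e_i$, where the $\ell_i$ form a basis of $(\fa/W)^*$. By \eqref{E:zero}, $A_{K_i}e_j=0$ for $j\neq i$. So $A_{K_i}$ has rank two, and its image is spanned by $e_i$ and $\eta_i=A_{K_i}e_i$. Write $\phi_iy$ for the horizontal part of $\eta_i$.

Apply Lemma~\ref{L:star} to $K_i$. The image of $\Lambda$ contains $e_i$ and $\zeta_i=\Lambda e_i$. The horizontal part of $\zeta_i$ is $2\phi_iy$, and $e_i,\zeta_i$ span a complement of $\ker A_{K_i}$. For $Z\in\ker\ell_i$, property (3) says that $A_Ze_i$ and $A_Z\zeta_i$ are orthogonal to $\ker A_{K_i}$. In particular $A_Ze_i\in\RR\eta_i$. So there is a hyperplane $\fa^i$ of $\ker\ell_i$ with
\begin{equation}\label{E:ai}
A_Ze_i=0\quad\text{and hence}\quad A_Z\zeta_i=0\qquad(Z\in\fa^i).
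\end{equation}

It follows that $S_{e_i}$ has rank two and kernel $\fa^i$. Thus $S_{e_i}=\ell_i\otimes\mu_i+\mu_i\otimes\ell_i$ with $\mu_i(K_j)=\delta_{ij}$. The $\mu_i,\ell_i$ form a basis of $(\fa/N)^*$. Let $K_i,Z_i$ be the dual basis. By \eqref{E:ai},
\[
F_{K_i}=\phi_i\,e_i\wedge y,\qquad F_{Z_i}=\psi_i\,e_i\wedge y
\]
for some numbers $\psi_i$.

We claim that $S_y(Z_i,Z_j)=0$ for $i\neq j$. If $\phi_i\neq0$, the vertical part of $A_{Z_j}\zeta_i=0$ gives $S_y(Z_j,\cdot)=0$. If $\phi_i=0$, then $\zeta_i\in\fa$ and $B(\zeta_i,\fa^i)=0$. So $\zeta_i$ is a non-zero multiple of $Z_i$ modulo $W$, and the claim follows again.

Hence $S_y=\sum_iq_i\,\ell_i\otimes\ell_i$. As $\curv(Z_i,Z_j)=-q_iq_j\geq0$, at most two of the $q_i$ are non-zero. If $q_i=\phi_i=\psi_i=0$ for some $i$, then $D=e_i^\perp$ is split, with $\fa_D=N+\spn(K_i,Z_i)$ and $\cone(\fa_D)=\RR e_i$. This gives type (A).

Otherwise, choose $i$ with $q_i=0$. Then $K_i$ and $Z_i$ are asymptotic, and \eqref{E:zero} gives $\phi_iq_j=\psi_iq_j=0$ for $j\neq i$. So all $q_j$ vanish, and $(\phi_j,\psi_j)\neq0$ for all $j$. Thus $\cone(\fa)=\cH'$ and the $F_Z$ span $y\wedge\cH$. The vector $V=y+\sum_i(\phi_iZ_i+\psi_iK_i)$ is annihilated by every $A_Z$ with $Z\in\fa$. Taking $Z=\partial_a$ shows that $V$ is tangent to $M$.

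Each $B_{\partial_a}$ has rank one. So $\partial_a$ lies in one of the planes $\spn(K_i,Z_i)$ modulo $N$, and $\nabla d_a=\pm e_i$. Since $F_{\partial_a}=0$, each plane contains at most one $\partial_a$. Therefore the $\nabla d_a$ are orthonormal. Finally, $\ft$ is the common kernel of the $B_{\partial_a}$. Hence $B(\ft,\ft)$ spans $\cH'$ and the radical of $B$ on $\ft$ is $N$. This gives type (C). \qed

\section{Points of type (C)}\label{S:twisted}

The sets $O$ of Proposition~\ref{P:walls} have dense union, so good points are dense in $M$. Generic points of the second example in Remark~\ref{R:sharp} are of type (C). We now show that such a point forces a parallel field on $M$, unless the orbit space has boundary.

\begin{prop}\label{P:noC}
Let $m\geq4$ and $k\geq2m-2$. If no circle in $T$ has a fixed point component of codimension two, then no good point is of type (C).
\end{prop}

\begin{proof}
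Suppose otherwise, and put $l=m-1\geq3$, so that $k=2l$. Let $\Omega\subset\Mreg$ be the open set where the $F_Z$ have no common kernel and span a space of dimension at least three. By O'Neill's formula, a good point lies in $\Omega$ exactly when it is of type (C). Let $\cK$ be the common kernel of the $A_Z$, $Z\in\ft$. Let $\Omega_1\subset\Omega$ be the open set where $\dim\cK$ is minimal.

\medskip\noindent\emph{Step 1: a parallel field.}
On a small set $O\subset\Omega_1$, let $V$ be a smooth unit section of $\cK\cap N^\perp$. At good points $A_ZV=0$ for all $Z\in\fa$, and $\cone(\fa)$ is a linear subspace. So \eqref{E:P} gives $\curv(V,Z)=0$. For $Z\in\ft$ this holds on all of $O$, by continuity.

Differentiating $A_ZV=0$ gives $A_Z\nabla_wV=-R(w,Z)V$. For $w=V$ we get $\nabla_VV\in\cK$, and hence $\nabla_VV=0$. Put $b=B(Z,Z)$. Then $\nabla_Vb=0$ by \eqref{E:R}, and $\ip{\nabla_wV}{b}=0$ for all $w$ by \eqref{E:P}. Therefore
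\[
\curv(b,V)=-\ip{\nabla_V\nabla_bV}{b}=\ip{\nabla_bV}{\nabla_Vb}=0 .
\]
The vectors $Z$, $b$ and $V$ span the tangent space, so $V$ lies in the nullity of $R$. Then $\nabla_wV\in\cK$ for all $w$, and $V$ is parallel. By density, $\cK$ is parallel and lies in the nullity of $R$ on all of $\Omega_1$.

Fix a good point $x\in O$, and let $\gamma$ be the geodesic with $\gamma'(0)=V$. As long as $\gamma$ stays in $\Omega_1$, all $Z$ and $A_Z$ are parallel along it. These data define $\Omega_1$, so $\gamma$ stays in a compact subset of $\Omega_1$ for all time.

The Gram matrix of a basis of $\ft$ is constant along $\gamma$, and its differential has rank $m-1$ on the closure of $T\cdot\gamma$. Near that closure, its level set is therefore locally a single leaf of the $(k+1)$-dimensional distribution $\ft+\cK$. So $T\cdot\gamma$ is compact, and there are $\ell>0$ and $\tau\in T$ with $\gamma'(\ell)=d\tau\,\gamma'(0)$.

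The fields $Z$, $B(Z,Z)$ and $\gamma'$ are parallel along $\gamma$ and span the tangent space. So parallel transport along $\gamma|_{[0,\ell]}$ equals $d\tau$. Continue $V$ as a parallel field near $\gamma$. Its time-$\ell$ map is a local isometry with the same $1$-jet as $\tau$ at $x$, so the two agree near $x$. Hence $\ell V$ is $\tau$-flat near $x$.

\medskip\noindent\emph{Step 2: a larger torus.}
Let $\cP$ be the plateau given by Lemma~\ref{L:loops}. The torus $T$ and the flow of $V$ generate an isometric action on $\cP$ of a torus $\widetilde T$. Its Lie algebra is $\fk=\ft\oplus\RR V$, of dimension $2l+1$, and its cohomogeneity is $l$.

The flow of $V$ preserves every $K\in\ft$, and hence it preserves the plateaus of $K$. The functions of Proposition~\ref{P:walls} are concave and bounded along its flow lines, so they are $\widetilde T$-invariant. Passing from $\ft$ to $\fk$ enlarges both $\fa$ and $N$ by $\RR V$. By Remark~\ref{R:general}, Proposition~\ref{P:local} applies to $\widetilde T$ on a dense subset of $\cP$, with $\dim\fa/N=2l$. So the regular part of $\cP/\widetilde T$ is flat, and the tensors $F_Z$ of this action vanish. By Lemma~\ref{L:standard}, all its interior singular points are standard.

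Let $\cP'$ be the component containing $x$ of the part of $\cP$ that lies over $\cP_{K_1}\cap\dots\cap\cP_{K_\nu}$. It is compact, locally convex and $\widetilde T$-invariant. Let $d$ be the distance to its boundary.

Let $\RR^l$ be the normal space to the $\widetilde T$-orbit at $x$. Let $\Delta\subset\RR^l$ consist of the $w$ for which $\exp(tw)$, $0\leq t\leq1$, stays in the interior of $\cP'$, and let $\sigma=\exp|_\Delta$. By Lemma~\ref{L:Riccati} and flatness, $d\sigma$ is given by parallel transport. So $\sigma$ is a totally geodesic isometric immersion that is orthogonal to the orbits. It meets every orbit in the interior of $\cP'$. The function $d\circ\sigma$ is locally concave and tends to zero at $\partial\Delta$, so $\Delta$ is convex.

Since the singular points are standard, their preimage in $\Delta$ is a locally finite union of hyperplane sections that intersect orthogonally. We call them \emph{mirrors}. Each mirror is fixed by a circle in $\widetilde T$ whose fixed set there has codimension two. The half-turn in this circle induces the reflection in the mirror. Hence this reflection preserves $\Delta$, all invariant functions, and the circles attached to the mirrors.

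The reflections in two non-parallel mirrors have a common fixed point in $\Delta$, by averaging. So any two mirrors are parallel or orthogonal. A parallel family consists either of a single mirror, or of infinitely many mirrors that carry at most two different circles. Let there be $f_1$ families of the first kind and $f_2$ of the second.

\medskip\noindent\emph{Step 3: there are $l$ mutually orthogonal mirrors.}
Let $\xi\in\fk^*$ vanish on the Lie algebras of all these circles. Then $\Psi_\xi$ is bounded on each set $\{d\geq\varepsilon\}$. The function $\Psi_\xi\circ\sigma$ is smooth, as one sees by dividing each vanishing Killing field by the equation of its mirror. It is convex by Lemma~\ref{L:Riccati}.

By \eqref{E:monotone}, $d$ does not decrease along the gradient flow of $\Psi_\xi\circ\sigma$. The norm of the gradient of a convex function does not decrease along that flow either. So boundedness forces $\Psi_\xi$ to be constant. By Lemma~\ref{L:Riccati}, $Y_\xi$ is then parallel near $x$, and so it belongs to $N\oplus\RR V$. Counting dimensions gives
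\[
f_1+2f_2\geq(2l+1)-(\nu+1)=2l-\nu .
\]
Each $d_a\circ\sigma$ is concave, and periodic in the direction normal to an infinite family. So the $\nu$ orthonormal vectors $\nabla d_a$ are orthogonal to these $f_2$ directions, and $f_2\leq l-\nu$. Therefore $f_1+f_2\geq l$.

By averaging, $l$ mutually orthogonal mirrors have a common point in $\Delta$. Let $v$ be its image. The slice at $v$ is $\CC^l$, and the isotropy algebra $\fk_v$ has a basis $\Theta_1,\dots,\Theta_l$, where $\Theta_i$ rotates the $i$-th coordinate.

\medskip\noindent\emph{Step 4: the contradiction.}
We identify a neighborhood of $v$ with its image in $M$. By hypothesis, the hyperplane $\ft\subset\fk$ contains no $\Theta_i$. So the orbits of $T$ and $\widetilde T$ through $v$ coincide. Since $l\geq3$, the algebra $\ft\cap\spn(\Theta_i:i\neq j)$ acts non-trivially on every coordinate except the $j$-th. Let $E_j\subset M$ be the component through $v$ of its zero set. It is a closed totally geodesic submanifold on which $T$ acts with cohomogeneity one, and the spaces $T_vE_j$ span $T_vM$.

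The torus acting effectively on $E_j$ has Lie algebra $\fk/\spn(\Theta_i:i\neq j)$. The orbit space of $E_j$ is an interval with $v$ at one end. The isotropy algebra at the other end has dimension at most one. As $\dim\fk=2l+1$, there is a non-zero $\xi\in\fk^*$ that vanishes on $\fk_v$ and on these $l$ further algebras.

Along a normal geodesic of $E_j$ the function $\Psi_\xi$ is convex and bounded, hence constant. By Lemma~\ref{L:Riccati}, $Y_\xi$ restricts to a parallel field $Y_j$ on $E_j$. Near the common point of the mirrors, $\Psi_\xi\circ\sigma$ is convex, invariant under the $l$ reflections, and constant on the coordinate axes. So it is constant there. Thus $Y_\xi$ is given by an element $Y\in\fk$ that is parallel on an invariant neighborhood of $v$.

Since $\widetilde T/T$ is a circle, $\exp(\ell'Y)=\tau'\in T$ for some $\ell'>0$. So $\ell'Y$ is $\tau'$-flat near $v$. Let $\cP''$ be its plateau. On $E_j$ the time-$\ell'$ map of $Y_j$ equals $\tau'$, because these isometries agree near $v$. Also $|Y_j|$ is constant. By the local description in Lemma~\ref{L:loops}, $\cP''$ contains $\ell'Y_j$ over all of $E_j$.

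The distance to $\partial\cP''$ is concave, so it is constant along every geodesic of $E_j$. By the first variation formula, a shortest geodesic from $v$ to $\partial\cP''$ is orthogonal to every $T_vE_j$. This is impossible.
\end{proof}

\section{The boundary of the orbit space}\label{S:boundary}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Suppose that no circle has a fixed point component of codimension two. Then no singular point is standard. By Proposition~\ref{P:noC}, every good point is of type (A) or (B). Let $\Omega=\Mreg$ if $m\geq5$. If $m=4$, let $\Omega\subset\Mreg$ be the open set of points that are not product points.

\medskip\noindent\emph{Case 1: $\Omega\neq\emptyset$.}
Let $\Omega'\subset\Omega$ be the open set where the nullity $\cE$ of $R^*$ has minimal dimension. There $\cE$ is a smooth, totally geodesic distribution on the orbit space \cite{Mal}. For $e\in\cE$ and $w\perp\cE$, let $C_ew$ be the component of $-\nabla_we$ orthogonal to $\cE$. The equation $R^*(e,\cdot)=0$ and the second Bianchi identity give the standard formulas
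\begin{equation}\label{E:C}
(\nabla_eC)_{e'}=C_{e'}C_e,\qquad(\nabla_eR^*)(w,w')=R^*(C_ew,w')+R^*(w,C_ew').
\end{equation}

Choose a good point of $\Omega'$. It is of type (A), and its vector $e$ satisfies $C_e=0$. Let $\gamma$ be the horizontal geodesic with $\gamma'(0)=e$. While $\gamma$ stays in $\Omega'$, \eqref{E:C} shows that $C_{\gamma'}=0$ and that $R^*$ and $C$ are parallel along $\gamma$.

We claim that $\gamma$ cannot leave $\Omega'$ at a point $p\in\Mreg$. The nullity at $p$ would have the same dimension, so we only need to show that $p$ is not a product point when $m=4$. In that case $\dim\cE$ is $1$ or $2$, because a flat open set consists of product points. At a product point the nullity has even dimension, so we may assume that $\dim\cE=2$. Then $C\neq0$ along $\gamma$, since otherwise $\gamma(0)$ would be a product point. Hence the tensor
\[
(\nabla_wR^*)(e',\cdot)=R^*(C_{e'}w,\cdot)\qquad(e'\in\cE,\ w\perp\cE)
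\]
is non-zero at $p$. At a product point it vanishes, by the second Bianchi identity. This proves the claim.

If $\gamma$ reached a singular point, then $R^*$ would be bounded along it, and that point would be standard by Lemma~\ref{L:standard}. So $\gamma(\RR)\subset\Omega'$. By O'Neill's formula $F_Z\gamma'=0$, and by Lemma~\ref{L:Riccati} every $Z\in\ft$ is parallel along $\gamma$. Thus $S_e$ vanishes on $\ft$.

Moreover, $|K_a|$ is constant along $\gamma$, so $\gamma$ stays in $\cP_{K_a}$. Then $d_a\circ\gamma$ is concave and non-negative on $\RR$, hence constant. So $e\perp\nabla d_a$ for all $a$, and $S_e=0$ on $\fa$. This contradicts (A).

\medskip\noindent\emph{Case 2: $m=4$ and every point of $\Mreg$ is a product point.}
Suppose that there is a singular point. By rescaling, all regular points of the quotient of its slice representation are product points. This quotient is a cone. Its radial vector $e$ lies in the nullity, and $\nabla_eR^*$ is a non-zero multiple of $R^*$. If one of the two planes had non-zero curvature, then $e$ would lie in the other. By the second Bianchi identity, the corresponding component of $\nabla_eR^*$ would vanish. So the cone is flat and the singular point is standard, a contradiction.

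Thus $M=\Mreg$, and $M/T$ is a closed $4$-orbifold with non-negative curvature operator. For $\xi\in\ft^*$, let $\vartheta_\xi$ be the $1$-form dual to $Y_\xi$. Its differential is basic. If $\xi\neq0$ and $d\vartheta_\xi=d\alpha$ with $\alpha$ basic, then $\vartheta_\xi-\alpha$ is a closed $1$-form without zeros. No such form exists on $M$. Hence $b_2(M/T)\geq k\geq6$.

By the Bochner formula, harmonic $2$-forms on $M/T$ are parallel. So the bundle $\Lambda^2$, of rank six, is flat, and $R^*=0$. O'Neill's formula then gives $d\vartheta_\xi=0$ for all $\xi$, which we have just excluded.
\end{proof}

\section{Equivariant classification}\label{S:class}

\begin{proof}[Proof of Theorem~\ref{T:A}]
By Proposition~\ref{P:local} we have $k\leq2m$, that is, $3k\leq2n$. So $k=\lfloor2n/3\rfloor$. We show by induction on $m$ that the action is isotropy-maximal. If $m\leq3$, then $n\leq9$ and Theorem~\ref{T:ES} applies.

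Let $m\geq4$. By Theorem~\ref{T:C}, some circle has a fixed point component $F$ of codimension two. It is totally geodesic, and a torus of rank $k-1$ acts effectively on it with cohomogeneity $m-1$. It suffices to find a point of $F$ where this torus has isotropy of dimension $m-1$. By Theorem~\ref{T:cyclic}, $\pi_1(F)$ is cyclic. If it is finite, we apply the induction hypothesis to the universal cover of $F$.

If it is infinite, the splitting theorem \cite{CG} shows that the universal cover is a Riemannian product $F'\times\RR$, where $F'$ is closed, simply connected and of dimension $n-3$. The lifted Killing fields project to an abelian algebra of dimension at least $k-2$ on $F'$. This algebra generates a torus $T'$ of rank $k'\geq k-2$. We have $3k'\leq2(n-3)$ and $3(k-2)\geq2(n-3)-2$. Therefore $k'=k-2=\lfloor2(n-3)/3\rfloor$, and the lifted algebra is the sum of the Lie algebra of $T'$ and the translations of $\RR$. The action of $T'$ has cohomogeneity $m-1$. By induction it has an isotropy group of dimension $m-1$, which gives the required point of $F$.

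So the action on $M$ is isotropy-maximal. By Theorem~\ref{T:ES}, $M$ is equivariantly diffeomorphic to $\mathcal Z/T^j$, with $j=\dim\mathcal Z-n\leq2n-3k$.
\end{proof}

\end{document}
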